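\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\fs}{\mathfrak s}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Oscillating multipliers and decoupling]{Oscillating spectral multipliers on two-step groups: sharp exponents for every $p$ via decoupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every $1<p<\infty$, the critical order for oscillating and for Mihlin--H\"ormander multipliers on an infinite family of two-step groups on which the topological dimension $d$ does not give the right answer. The order equals $d|1/p-1/2|$ on an interval around $p=2$ and then passes through a sequence of corners, whose number is unbounded in the family. On the free two-step group with four generators it is $\max\{10|1/p-1/2|,\,13|1/p-1/2|-1/2\}$. The upper bounds come from decoupling for the varieties of skew-symmetric matrices of given rank.
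\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a stratified Lie group of topological dimension $d$ and homogeneous dimension $Q$. An inner product on the first layer determines a sublaplacian $\cL=-\sum X_j^2$, the $X_j$ being the left invariant fields of an orthonormal basis. We are interested in the operators $m(\sqrt{\cL})$, and above all in the oscillating multipliers
$$
m_{\theta,\beta}(\lambda)=e^{i\lambda^\theta}\lambda^{-\theta\beta/2}\chi_\infty(\lambda),\qquad \theta>0,\ \beta\ge0,
$$
where $\chi_\infty$ is smooth, vanishes near $0$ and equals $1$ near infinity. For $1<p<\infty$ let $\fs_p(\cL)$ be the infimum of those $s$ for which
\begin{equation}\label{MH}
\|m(\sqrt{\cL})\|_{p\to p}\le C\sup_{t>0}\|m(t\,\cdot)\chi_0\|_{L^\infty_s}
\end{equation}
holds for all $m$; here $0\ne\chi_0\in C_c^\infty(0,\infty)$. The right side is finite for $m_{\theta,\beta}$ when $s<\beta/2$. Throughout the paper
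$$
a=|1/p-1/2|,\qquad q=\max\{p,p'\},\qquad\text{so that } 1/q=1/2-a .
$$
The simplest case of our results is the following.

\begin{theorem}\label{free}
Let $\cL$ be a sublaplacian on the free two-step group $N_{4,2}$ with four generators, for which $d=10$. Then for all $1<p<\infty$
$$
\fs_p(\cL)=\max\{10a,\ 13a-1/2\}.
$$
In particular $\fs_p(\cL)=d\,|1/p-1/2|$ if and only if $3/2\le p\le3$. For $\theta\ne1,2$ the operator $m_{\theta,\beta}(\sqrt\cL)$ is bounded on $L^p$ if $\beta/2>\fs_p(\cL)$ and unbounded if $\beta/2<\fs_p(\cL)$. The same is true of the wave operator, $\theta=1$, when $a\ge1/6$.
\end{theorem}

For $n\ge2$ and $r\ge1$ let $G_{n,r}$ be the two-step group whose Lie algebra is
$$
\R^{n\times r}\oplus\so(n),\qquad [x,y]=xy^T-yx^T .
$$
It is the nilradical of a maximal parabolic subgroup of $SO(n+r,n)$, its dimension is $d=nr+\binom n2$, and $G_{n,1}$ is the free group $N_{n,2}$. Put
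\begin{equation}\label{sigma}
\sigma_k(p)=da+2k(n-2k-r)\,a-\frac1q\binom{n-2k}2,\qquad
\sigma(p)=\max\Bigl\{da,\max_{1\le k\le n/2}\sigma_k(p)\Bigr\}.
\end{equation}
We call a property \emph{generic} if it holds for all inner products on $\R^{n\times r}$ outside a proper real analytic subset.

\begin{theorem}\label{main}
Let $n\le 2r+2$ and $1<p<\infty$. Every sublaplacian on $G_{n,r}$ satisfies $\fs_p(\cL)\le\sigma(p)$, so $m_{\theta,\beta}(\sqrt\cL)$ is bounded on $L^p$ when $\beta/2>\sigma(p)$. Moreover
$$
\fs_p(\cL)=\sigma(p)\qquad\text{for all }1<p<\infty
$$
holds for every sublaplacian if $r\le2$, and for a generic one if $r\ge3$. For these sublaplacians $m_{\theta,\beta}(\sqrt\cL)$ is unbounded on $L^p$ when $\beta/2<\sigma(p)$, provided $\theta\ne1,2$, or $\theta=1$ and $\sigma(p)>da$.
\end{theorem}

We always have $\sigma(p)=da$ for $p$ near $2$. On $G_{8,3}$, for instance,
$$\sigma(p)=\max\{52a,\ 62a-3,\ 73a-15/2\},$$
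and on $G_{2r+2,r}$ the number of corners tends to infinity with $r$. Both theorems follow from upper and lower bounds valid for all $n$ and $r$; see Section \ref{general}.

Let us recall what was known. The theorem of Christ \cite{C} and Mauceri and Meda \cite{MaMe} gives $\fs_p(\cL)\le Qa$ on every stratified group. Hebisch \cite{He} and M\"uller and Stein \cite{MS} replaced $Q$ by $d$ on groups of Heisenberg type. On those groups Bramati, Ciatti, Green and Wright \cite{BCGW}, building on the wave estimates of M\"uller and Seeger \cite{MSe}, proved that $m_{\theta,\beta}(\sqrt\cL)$ is bounded at the endpoint $\beta/2=da$. They stressed the link between oscillating multipliers and the minimal smoothness in \eqref{MH}, and their paper is our starting point. The bound $\fs_p(\cL)\le da$ holds on many other two-step groups, for example when $d\le7$ \cite{MM14}. Martini, M\"uller and Nicolussi Golo \cite{MMN}, extending \cite{MM16}, proved that $\fs_p(\cL)\ge da$ always, and asked whether equality holds.

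Yang \cite{Y} has recently shown that it need not. He constructs a two-step group on which the threshold for weak type $(1,1)$ exceeds $d/2$, computes that threshold, and deduces that $\fs_p(\cL)>da$ for $p$ close to $1$ or $\infty$. His threshold depends discontinuously on the inner product, so a genericity assumption such as ours is natural. These results do not determine $\fs_p(\cL)$ for a given $p\neq2$, nor do they say whether the topological dimension keeps any role once it fails at $p=1$. As far as we know, in every case computed before, $\fs_p(\cL)$ is the linear function of $a$ obtained by interpolating between $L^1$ and $L^2$. Theorem \ref{main} shows that this interpolation can fail to be sharp for every $p\neq2$, and that the topological dimension can remain the exact answer on an interval of exponents.

The term $\sigma_k$ comes from the central frequencies $\mu\in\so(n)$ near the variety of matrices of rank $2k$. This variety is curved. We cut a neighbourhood of it into nearly flat boxes, and show that the contribution of one box obeys an $L^1$ bound better than the Euclidean one. The boxes are then summed by $\ell^q$ decoupling, as in Wolff's approach to local smoothing \cite{W}. When $n\le2r+2$ the gain on each box pays for the decoupling loss near $p=2$. Further from $2$ the loss is larger, and we show that it really occurs.

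We do not treat the endpoint $\beta/2=\sigma(p)$ or lower bounds for $\theta=2$. For $n>2r+2$ our upper and lower bounds do not meet near $p=2$.

\subsection*{Notation}
Constants in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on $\cL$, on the exponents and on a small number $\varepsilon>0$, but not on the large parameter $R$. We write $A\lessapprox B$ for $A\lesssim R^{C\varepsilon}B$ with $C$ independent of $\varepsilon$. A quantity is \emph{negligible} if it is $O(R^{-N})$ for every $N$. When $k$ is given, $\nu=n-2k$ and $c=\binom\nu2$.

\subsection*{Outline of paper}
Section \ref{groups} collects facts about the groups and the decoupling inequality. In Section \ref{general} we state the general bounds and reduce the upper one to a single scale. That estimate is proved in Sections \ref{first}--\ref{last}. Section \ref{lowersec} contains the lower bounds.

\section{The groups $G_{n,r}$ and decoupling for quadratic forms}\label{groups}

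We write the elements of $G=G_{n,r}$ as $(x,u)\in\R^{n\times r}\times\so(n)$, with product $(x,u)(y,v)=(x+y,u+v+\frac12[x,y])$. Let $\langle\cdot,\cdot\rangle$ be the inner product on $\R^{n\times r}$ that defines $\cL$. We identify $\so(n)$, of dimension $d_2=\binom n2$, with its dual by $\mu\cdot u=\frac12\tr(\mu^Tu)$, and define skew-adjoint maps $J_\mu$ by
$$
\langle J_\mu x,y\rangle=\mu\cdot[x,y]=\tr(x^T\mu y).
$$
Thus $\ker J_\mu=\{x:\mu x=0\}$. We put $f^\mu(x)=\int f(x,u)e^{-i\mu\cdot u}du$ and $U=-i\nabla_u$. The left and right invariant fields attached to $y\in\R^{n\times r}$ are
$$
X_y=\partial_y+\tfrac12\partial_{[x,y]},\qquad \widetilde X_y=\partial_y-\tfrac12\partial_{[x,y]},
$$
and $\nabla$ denotes the left invariant horizontal gradient.

The map sending $F$ to the convolution kernel of $F(\cL)$ is continuous from $\mathcal S(\R)$ to $\mathcal S(G)$ \cite{Hu}. The kernel of $\cos(t\sqrt\cL)$ is supported in the Carnot--Carath\'eodory ball of radius $|t|$ \cite{Me}. Fix an even Schwartz function $\varphi$ with $\widehat\varphi$ supported in $[-1,1]$, with $\varphi(0)=0$, and with no zeros in $[1/2,2]$. The kernel $\kappa$ of $\varphi(\sqrt\cL)$ then lies in $C_c^\infty(G)$.

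We need the $\ell^qL^q$ case of the main theorem of Guo, Oh, Zhang and Zorin-Kranich. For Theorem \ref{free} the earlier result of Bourgain and Demeter on hypersurfaces \cite{BD} is enough.

\begin{theorem}[\cite{GOZZ}]\label{GOZZ}
Let $\mathbf Q:\R^N\to\R^{N'}$ be a tuple of quadratic forms, and let $2\le q<\infty$ and $K\ge1$. Partition a fixed cube of $\R^N$ into cubes $\Box$ of side $\approx1/K$. Suppose that $\widehat{f_\Box}$ is supported where $\operatorname{dist}(\xi,\Box)\lesssim K^{-1}$ and $|\eta-\mathbf Q(\xi)|\lesssim K^{-2}$. Then
\begin{equation}\label{dec}
\Bigl\|\sum f_\Box\Bigr\|_q\lesssim K^{\Gamma+\varepsilon}\Bigl(\sum\|f_\Box\|_q^q\Bigr)^{1/q},
\end{equation}
where
$$
\Gamma=\max_{V,\mathcal T}\Bigl[(\dim V+\dim V_0)\Bigl(\frac12-\frac1q\Bigr)-\frac{2\operatorname{codim}\mathcal T}{q}\Bigr].
$$
The maximum is over subspaces $V\subset\R^N$ and $\mathcal T\subset\R^{N'}$, and $V_0\subset V$ is the common radical of the forms $T\cdot\mathbf Q|_V$, $T\in\mathcal T$.
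\end{theorem}

In \cite{GOZZ} the formula is written in terms of the number $\dim V-\dim V_0$ of variables on which these forms depend. Let $\Omega=\left(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\right)\in\so(2k)$ and
$$
\gamma_k=\max\{k\nu a,\ 2k\nu a-c/q\}.
$$

\begin{lemma}\label{quad}
For $\mathbf Q:\R^{2k\times\nu}\to\so(\nu)$, $\mathbf Q(Y)=Y^T\Omega Y$, inequality \eqref{dec} holds with $\Gamma=2\gamma_k$.
\end{lemma}

\begin{proof}
If $\nu\le1$ then $c=0$, and the bound $K^{4k\nu a}$ follows by interpolation between $q=2$ and $q=\infty$. Let $\nu\ge2$. We use the usual counting argument for tensors with uniform marginals.

Consider the trilinear form $\tr(T^TY^T\Omega Y')$, which is symmetric in $Y,Y'$. Fix one of its three arguments and sum the squares as the other two run through Euclidean orthonormal bases. The result is a constant times the squared norm of the fixed argument, because $\sum_TTT^T$ is scalar and $\sum_Y|YT|^2$ is a multiple of $|T|^2$. The form vanishes on $V\times V_0\times\mathcal T$. So, in bases adapted to these subspaces, every nonzero coefficient has an index in $V^\perp$, $V_0^\perp$ or $\mathcal T^\perp$ respectively. Summing the squares of the coefficients gives
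$$
1\le\frac{\operatorname{codim}V}{2k\nu}+\frac{\operatorname{codim}V_0}{2k\nu}+t,\qquad t=\frac{\operatorname{codim}\mathcal T}{c}\in[0,1].
$$
Hence $\dim V+\dim V_0\le2k\nu(1+t)$ and $\Gamma\le\max_{0\le t\le1}[2k\nu(1+t)a-2tc/q]=2\gamma_k$.
\end{proof}

\section{A more general formulation}\label{general}

From now on $n\ge2$, $r\ge1$ and the inner product are arbitrary.

\begin{theorem}\label{upper}
For $1<p<\infty$ we have $\fs_p(\cL)\le\sigma^+(p)$, where
$$
\sigma^+(p)=da+\max\Bigl\{0,\max_{1\le k\le n/2}(\gamma_k-2kra)\Bigr\}.
$$
\end{theorem}

For invertible $A\in\so(2k)$ put
$$
e(A)=\tfrac12\tr|J_{\diag(A,0)}| .
$$
This function is positive, real analytic and homogeneous of degree one, so $A$ lies in the kernel of its Hessian $e''(A)$. We call $k$ \emph{admissible} if this kernel is one-dimensional for some $A$. Clearly $k=1$ is always admissible.

\begin{theorem}\label{lower}
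Let $\theta>0$, $\theta\ne2$, and suppose that $m_{\theta,\beta}(\sqrt\cL)$ is bounded on $L^p(G)$. Then $\beta/2\ge\sigma_k(p)$ for every admissible $k$ with $1\le k\le n/2-1$. If $\theta\ne1$, then also $\beta/2\ge da$.
\end{theorem}

\begin{lemma}\label{generic}
If $r\ge3$, then for a generic inner product every $k\le n/2$ is admissible.
\end{lemma}

\begin{proof}
The Hessian $e''(\Omega)$ depends analytically on the inner product, so one example for each $k$ suffices. Take $\langle x,y\rangle=\sum_ix_i^T\diag(M_i,I_\nu)y_i$, where $x_i,y_i$ are the columns, and $M_i=\diag(S_i,S_i^{-1})$ with $S_i$ positive definite of size $k$. Then
$$e(A)=\tfrac12\sum_i\tr|M_i^{-1/2}AM_i^{-1/2}|,\qquad M_i^{-1/2}\Omega M_i^{-1/2}=\Omega .$$
At an invertible Hermitian matrix with eigenvalues $\lambda_i$, the second derivative of $\tr|\cdot|$ in the direction $N$ is $4\sum_{\lambda_i>0>\lambda_j}|N_{ij}|^2/(\lambda_i-\lambda_j)$. Therefore $N=\left(\begin{smallmatrix}N_1&N_2\\-N_2^T&N_3\end{smallmatrix}\right)$ lies in $\ker e''(\Omega)$ if and only if each $M_i^{-1/2}NM_i^{-1/2}$ commutes with $\Omega$. This means
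$$
N_1=S_iN_3S_i,\qquad N_2S_i=S_iN_2^T\qquad(1\le i\le r).
$$
Let $S_1=I$, let $S_2$ be diagonal with distinct entries larger than $1$, and let $S_3$ have no zero entry. The first two choices force $N_1=N_3=0$ and $N_2$ to be diagonal. The third forces $N_2$ to be scalar.
\end{proof}

\begin{proof}[Proof of Theorems \ref{free} and \ref{main}]
We have $da+\gamma_k-2kra=\max\{da+k(\nu-2r)a,\ \sigma_k(p)\}$. If $n\le2r+2$ then $\nu\le2r$ for all $k\ge1$, so $\sigma^+=\sigma$. Next, $\sigma_k(p)>da$ requires $\nu>r$, and then $\nu\ge2$ and $2k\le r+1$. For $r\le2$ this leaves only $k=1$. Theorem \ref{main} now follows from Theorems \ref{upper} and \ref{lower} and Lemma \ref{generic}. So does Theorem \ref{free}, since $\sigma_1=13a-1/2$ on $G_{4,1}$.
\end{proof}

To count corners when $n=2r+2$, put $y=1/(qa)\in(0,\infty)$ and note that
$$(\sigma_k-da)/a=(n-\nu)(\nu-r)-y\tbinom\nu2$$
is strictly concave in $\nu$. Its maximum is at a given $\nu$ when $y=(3r+2-2\nu)/(\nu-\frac12)$, and then equals $(3r+1)\nu^2/(2\nu-1)-nr$. Hence each even $\nu$ with $4(r+1)/3\le\nu<3r/2+1$ contributes its own linear piece to $\sigma$.

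Without the restriction on $n$, the two theorems still give $\fs_p(\cL)=\sigma(p)$ for $p$ near $1$ or $\infty$, when $r\ge3$ and $\cL$ is generic. They also give $\fs_p(\cL)=22a-3/2$ on $N_{5,2}$ for $a\ge1/4$.

The core of Theorem \ref{upper} is the following estimate at a single scale.

\begin{proposition}\label{single}
Let $R\ge2$ be a power of $2$. Let $H$ be even, with $\widehat H$ supported in $[-R,R]$ and $\|H\|_\infty+\|H\|_2\le1$. Then $T=(\varphi^2H)(\sqrt\cL)$ satisfies $\|T\|_{q\to q}\lessapprox R^{\sigma^+(p)}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{upper}]
We sum the scales with the sharp maximal function, in the manner of Seeger \cite{S}. By duality we may work on $L^q$ with $q>2$. Let $s>\sigma^+(p)$ and let the supremum in \eqref{MH} be $1$. Write $m(\lambda)=\sum_j(\varphi^3F_j)(2^{-j}\lambda)$, with $F_j$ even, supported in $1/2\le|\lambda|\le2$ and bounded in $L^\infty_s$. A Littlewood--Paley decomposition gives $F_j=C\sum_RR^{-s}H_{j,R}$, with $H_{j,R}$ as in Proposition \ref{single}. Fix $R$ and put $T_j=(\varphi^3H_{j,R})(2^{-j}\sqrt\cL)$. It suffices to prove $\|\sum_jT_j\|_{q\to q}\lessapprox R^{\sigma^+(p)}$ for finite sums.

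The kernel of $T_j$ is supported in a ball of radius $4R2^{-j}$, and its horizontal gradient is $O(2^{j(Q+1)})$. Let $M$ be the Hardy--Littlewood maximal operator, and consider the mean oscillation of $\sum T_jf$ on a ball of radius $\rho$. The terms with $2^j\rho\ge R$ depend only on $f$ in a fixed multiple of the ball, and their sum is bounded on $L^2$. A term with $2^j\rho\le R^{-Q}$ has oscillation $O(2^j\rho R^QMf)$. There remain $O(\log R)$ terms. Thus
$$
\Bigl(\sum_jT_jf\Bigr)^\sharp\lesssim M(|f|^2)^{1/2}+(\log R)\,M\bigl(\sup_j|T_jf|\bigr).
$$
By Proposition \ref{single} and dilation invariance,
$$
\bigl\|\sup_j|T_jf|\bigr\|_q\lessapprox R^{\sigma^+(p)}\Bigl(\sum_j\|\varphi(2^{-j}\sqrt\cL)f\|_q^q\Bigr)^{1/q}\lesssim R^{\sigma^+(p)}\|f\|_q ,
$$
where the last step is by interpolation between $q=2$ and $q=\infty$. The Fefferman--Stein inequality finishes the proof.
\end{proof}

\section{The first part of the proof of Proposition \ref{single}}\label{first}

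Let $\chi_\mu(\xi)=\chi(R(\xi-\mu))$, $\mu\in R^{-1}\mathbb Z^{d_2}$, be a partition of unity on $\so(n)$, with $0\le\chi\in C_c^\infty$. Let $\psi\in C_c^\infty(\so(n))$ equal $1$ near $0$. The kernel of $(\varphi H)(\sqrt\cL)$ has $L^1$ norm $O(R^{Q/2})$ by Cauchy--Schwarz, and $\|(1-\psi(R^{-\varepsilon}U))\kappa\|_1$ is negligible. So $T(1-\psi(R^{-\varepsilon}U))$ has negligible norm. Since $\psi(R^{-\varepsilon}U)$ is uniformly bounded on $L^q$, it remains to estimate
\begin{equation}\label{sum}
\sum_{|\mu|\lesssim R^\varepsilon}T\chi_\mu(U).
\end{equation}
We first locate the kernel of each term. With $C$ large, put
$$
S_\mu=\{(x,u):\ |x|\le CR,\ \ |\mu x|\le R^\varepsilon,\ \ |u|\le CR^2,\ \ |\mu u|\le CR^{1+2\varepsilon}\},
$$
where $\mu x$ and $\mu u$ are matrix products.

\begin{lemma}\label{loc}
For $|\mu|\lesssim R^\varepsilon$, the kernel of $T\chi_\mu(U)$ has negligible $L^1$ norm outside $S_\mu$.
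\end{lemma}

\begin{proof}
The kernel is $(2\pi)^{-1}\int\widehat H(t)v(t)\,dt$, where
$$
v(t)=\varphi(\sqrt\cL)\cos(t\sqrt\cL)\chi_\mu(U)\kappa .
$$
As $\|\widehat H\|_1\lesssim R^{1/2}$, it is enough to prove the claim for $v(t)$, $0\le t\le R$. This Schwartz function is the convolution in $u$ of a modulated Schwartz bump of width $R$ with a function of $L^2$ norm $O(1)$ supported where $|x|\lesssim R$ and $|u|\lesssim R^2$. That gives the first and third conditions. By Cauchy--Schwarz, it now suffices to show that the $L^2$ norm of $v(t)$ is negligible where the second or the fourth fails.

Right invariant fields commute with left invariant operators, so they can be moved onto $\kappa$. Left invariant fields are absorbed by $\varphi(\sqrt\cL)$. Hence all mixed left and right invariant derivatives of $v$ and $\partial_tv$ are $O(1)$ in $L^2$. The operator $X_y-\widetilde X_y$ multiplies $f^\xi(x)$ by $i\tr(x^T\xi y)$. On the support of $v^\xi(x)$ we have $|\mu x-\xi x|\lesssim1$. Writing $\mathcal E=|\partial_tv|^2+|\nabla v|^2$, we obtain from Plancherel's theorem
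\begin{equation}\label{moments}
\int_G|\mu x|^{N}\bigl(|v|^2+\mathcal E\bigr)\lesssim_N1\qquad\text{for all }N .
\end{equation}
This gives the second condition.

For the fourth, consider the matrix valued function
$$
\Phi(x,u)=\mu\bigl(u+\tfrac12xx^T\bigr),\qquad\text{which satisfies}\quad X_y\Phi=\mu xy^T .
$$
Thus $|\nabla\Phi|\le C_1|\mu x|$. Let $w=w_0(|\Phi|-R^{1+2\varepsilon}-C_1R^\varepsilon t)$, where $w_0$ is smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Since $\partial_t^2v+\cL v=0$,
$$
\frac d{dt}\int w\mathcal E\le\int(\partial_tw+|\nabla w|)\mathcal E\lesssim\int_{|\mu x|>R^\varepsilon}|\mu x|\,\mathcal E,
$$
which is negligible by \eqref{moments}. At $t=0$ we have $|x|\lesssim1$ on the support of $v$, so $w\ne0$ forces $|u|\gtrsim R^{1+\varepsilon}$. Hence $\int w(|v|^2+\mathcal E)$ is negligible at $t=0$.

It follows that $\partial_tv$, and then $v$, has negligible $L^2$ norm on $\{|\Phi|\ge(C_1+2)R^{1+2\varepsilon}\}$ for $0\le t\le R$. Finally, $|\mu u|\lesssim|\Phi|+|\mu x||x|$.
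\end{proof}

\section{A decomposition of the central frequencies}\label{decomp}

For a rectangular matrix $P$ put $g_P=\left(\begin{smallmatrix}I&P\\0&I\end{smallmatrix}\right)$. Then
\begin{equation}\label{schur}
g_P^T\begin{pmatrix}A&0\\0&S\end{pmatrix}g_P=\begin{pmatrix}A&AP\\P^TA&P^TAP+S\end{pmatrix}.
\end{equation}
We apply Gaussian elimination with complete pivoting to each $\mu$ in \eqref{sum}. Permute the indices so that an entry $p_1$ of largest modulus is in position $(1,2)$, and write $\mu$ in the form \eqref{schur} with $A$ of size $2$. The entries of $P$ are at most $1$ in modulus, and those of $S$ at most $3|p_1|$. Repeat with $S$, and stop when all remaining entries are at most $1/R$ in modulus. After a permutation we obtain
\begin{equation}\label{LDL}
\mu=g_\mu^TD_\mu g_\mu,\qquad D_\mu=\diag(p_1\Omega_1,\dots,p_l\Omega_1,S_l),\qquad|S_l|\lesssim1/R .
\end{equation}
Here $\Omega_1=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, the matrix $g_\mu$ is upper unitriangular with entries of modulus at most $1$, and $|p_{j+1}|\le3|p_j|$. Choose powers of two $b_1\ge\dots\ge b_l\ge b_{l+1}=1/R$ with $b_j\approx|p_j|$ for $j\le l$.

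There are $\lessapprox1$ possibilities for the permutation, $l$ and the $b_j$. We may therefore restrict \eqref{sum} to the set $\mathcal M$ of those $\mu$ for which these data are fixed. Relabelling indices, we take the permutation to be the identity. Let
$$
\Delta=\diag(\delta_1,\dots,\delta_n)=\diag(b_1,b_1,\dots,b_l,b_l,1/R,\dots,1/R).
$$

\begin{lemma}\label{flag}
There is a partition of $\mathcal M$ into sets $B$ such that
\begin{equation}\label{cluster}
|\Delta^{1/2}g_\mu g_{\mu'}^{-1}\Delta^{-1/2}|\lesssim1\qquad\text{for }\mu,\mu'\in B,
\end{equation}
and such that, whenever $f_\mu\in L^q(\so(n))$ has Fourier support within $O(1/R)$ of $\mu$,
\begin{equation}\label{flagdec}
\Bigl\|\sum_{\mu\in\mathcal M}f_\mu\Bigr\|_q\lessapprox\prod_{k=1}^l\Bigl(\frac{b_k}{b_{k+1}}\Bigr)^{\gamma_k}\Bigl(\sum_B\Bigl\|\sum_{\mu\in B}f_\mu\Bigr\|_q^q\Bigr)^{1/q}.
\end{equation}
\end{lemma}

\begin{proof}
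We iterate Lemma \ref{quad}, following the scheme of Pramanik and Seeger \cite{PS}. Let $\Delta_\rho=\diag(\max\{\delta_i,\rho\})$. Call a subset of $\mathcal M$ a \emph{$\rho$-cluster} if it satisfies \eqref{cluster} with $\Delta_\rho$ in place of $\Delta$. The set $\mathcal M$ is a $b_1$-cluster, and we want a partition into $b_{l+1}$-clusters. So it suffices to split a $b_k$-cluster into $b_{k+1}$-clusters at a cost $\lessapprox(b_k/b_{k+1})^{\gamma_k}$.

Let $B$ be a $\rho$-cluster with $b_{k+1}\le\rho\le b_k$. Choose $\mu_*\in B$ and make the linear change of frequency variables
$$
\xi\mapsto\tilde\xi=\Delta_\rho^{-1/2}g_{\mu_*}^{-T}\,\xi\,g_{\mu_*}^{-1}\Delta_\rho^{-1/2}.
$$
For $\mu\in B$ we have $\tilde\mu=\tilde g_\mu^T(\Delta_\rho^{-1/2}D_\mu\Delta_\rho^{-1/2})\tilde g_\mu$, where $\tilde g_\mu=\Delta_\rho^{1/2}g_\mu g_{\mu_*}^{-1}\Delta_\rho^{-1/2}$ is unitriangular and bounded. Factor $\tilde g_\mu=\diag(g',g'')g_{P_\mu}$ with blocks of sizes $2k$ and $\nu$. Then $\tilde\mu$ has the form \eqref{schur}, with $A=A_\mu$ and $P=P_\mu$, where
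\begin{equation}\label{normal}
|A_\mu|+|A_\mu^{-1}|+|P_\mu|\lesssim1,\qquad|S|\lesssim b_{k+1}/\rho .
\end{equation}

We begin at $\rho=b_k$ by splitting the cluster into $\lessapprox1$ parts on each of which $A_\mu$ varies by $O(R^{-\varepsilon})$. By the triangle inequality this costs $\lessapprox1$. The property persists when $\rho$ decreases and $\mu_*$ is replaced by another member of the cluster. Indeed, the $g_\mu$ are triangular, so these changes only apply one bounded congruence to all the $A_\mu$.

Now we lower $\rho$ from $b_k$ to $b_{k+1}$ in $O(1/\varepsilon)$ steps $\rho\to\rho/K^2$, with $K^2\le R^\varepsilon$. In one step, write $A_{\mu_*}=h^T\Omega h$ with $h$ and $h^{-1}$ bounded. Use as coordinates the blocks $\tilde\xi_{11}$, $\tilde\xi_{22}$ and $Y=hA_{\mu_*}^{-1}\tilde\xi_{12}$. If $|\xi-\mu|\lesssim1/R$, then $|\tilde\xi-\tilde\mu|\lesssim1/(R\rho)\le K^{-2}$. So \eqref{schur} and \eqref{normal} give, on the Fourier support of $f_\mu$,
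$$
Y=hP_\mu+O(K^{-2}),\qquad\tilde\xi_{22}=Y^T\Omega Y+O(K^{-2}).
$$
Split $B$ according to the cube of side $1/K$ that contains $hP_\mu$. By Lemma \ref{quad}, and Fubini's theorem in the variables dual to $\tilde\xi_{11}$, this costs $O(K^{2\gamma_k+\varepsilon})$.

If $\mu,\mu'$ lie in the same part, the upper right block of $\tilde g_\mu\tilde g_{\mu'}^{-1}$ is $O(1/K)$. Replacing $\Delta_\rho$ by $\Delta_{\rho/K^2}$ multiplies this block by $K$ and leaves the others unchanged. Each part is therefore a $\rho/K^2$-cluster. Multiplying the costs of the $O(1/\varepsilon)$ steps proves the lemma.
\end{proof}

\section{The last step in the proof of Proposition \ref{single}}\label{last}

For $B$ as in Lemma \ref{flag}, let $\chi_B=\sum_{\mu\in B}\chi_\mu$ and let $K_B$ be the kernel of $T\chi_B(U)$.

\begin{lemma}\label{box}
We have $\displaystyle\|K_B\|_1^2\lessapprox R^{d_2}\prod_{i=1}^n\delta_i^{-r}=R^d\prod_{k=1}^l(b_k/b_{k+1})^{-2kr}$.
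\end{lemma}

\begin{proof}
Fix $\mu_*\in B$. By \eqref{LDL} and \eqref{cluster}, the $(i,j)$ entry of $g_{\mu_*}^{-T}\xi g_{\mu_*}^{-1}$ is $O((\delta_i\delta_j)^{1/2})$ on the support of $\chi_B$. Congruence by a unitriangular matrix preserves volume in $\so(n)$, so
\begin{equation}\label{L2}
\|K_B\|_2^2\lesssim\|\chi_B(U)\kappa\|_2^2\lesssim\prod_{i<j}(\delta_i\delta_j)^{1/2}.
\end{equation}

Next we bound the measure of $\bigcup_{\mu\in B}S_\mu$. By \eqref{LDL}, $|\Delta g_\mu z|\lesssim|\mu z|+|z|/R$ for all $z\in\R^n$. Hence $S_\mu$ is contained in
$$
S_\mu^*=\{(x,u):\ |\Delta g_\mu x|\lessapprox1,\ \ |\Delta g_\mu ug_\mu^T|\lessapprox R\},\qquad
|S_\mu^*|\lessapprox\prod_i\delta_i^{-r}\prod_{i<j}\frac R{\delta_i}.
$$
Let $\mathcal N_t$ be the set of upper unitriangular $g$ for which the entries of $\Delta^tg\Delta^{-t}$ are at most $1$ in modulus. Its Haar measure is $\approx\prod_{i<j}(\delta_j/\delta_i)^t$. Take a maximal subset $B'\subset B$ for which the sets $\mathcal N_1g_{\mu'}$, $\mu'\in B'$, are disjoint. By \eqref{cluster} they all lie in a set of the form $\mathcal N_{1/2}g_{\mu_*}$, with the bound $1$ replaced by a larger constant. Thus
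$$\#B'\lesssim\prod_{i<j}(\delta_i/\delta_j)^{1/2}.$$
By maximality, for each $\mu\in B$ there is $\mu'\in B'$ with $|\Delta g_{\mu'}g_\mu^{-1}\Delta^{-1}|\lesssim1$. Then $S_\mu\subset S_{\mu'}^*$, after enlarging the constants. Therefore
\begin{equation}\label{vol}
\Bigl|\bigcup_{\mu\in B}S_\mu\Bigr|\lessapprox\prod_i\delta_i^{-r}\prod_{i<j}\frac R{(\delta_i\delta_j)^{1/2}} .
\end{equation}
Since $\#B\le R^{O(1)}$, Lemma \ref{loc} shows that $K_B$ has negligible $L^1$ norm outside this union. Now apply Cauchy--Schwarz with \eqref{L2} and \eqref{vol}. The equality in the statement follows from $\prod_i(R\delta_i)=\prod_{j\le l}(Rb_j)^2=\prod_k(b_k/b_{k+1})^{2k}$.
\end{proof}

The map $f\mapsto(T\chi_B(U)f)_B$ has norm $O(1)$ from $L^2$ to $\ell^2(L^2)$, and norm at most $\sup_B\|K_B\|_1$ from $L^\infty$ to $\ell^\infty(L^\infty)$. So its norm from $L^q$ to $\ell^q(L^q)$ is $O(\sup_B\|K_B\|_1^{2a})$. Apply \eqref{flagdec} in the variable $u$ for each $x$, integrate in $x$, and use Lemma \ref{box}. This gives
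$$
\Bigl\|\sum_{\mu\in\mathcal M}T\chi_\mu(U)\Bigr\|_{q\to q}\lessapprox R^{da}\prod_{k=1}^l\Bigl(\frac{b_k}{b_{k+1}}\Bigr)^{\gamma_k-2kra}.
$$
The ratios $b_k/b_{k+1}$ are at least $1$, and their product is $Rb_1\lessapprox R$. Hence the right side is $\lessapprox R^{\sigma^+(p)}$. This proves Proposition \ref{single}, and with it Theorem \ref{upper}.

\section{The proof of Theorem \ref{lower}}\label{lowersec}

We test the kernel against a piece of itself with frequencies near the matrices of rank $2k$. The bound $\beta/2\ge da$ is the case $k=0$ of the argument, and is close to \cite{MM16}. In that case $\nu=n$, $c=d_2$ and $e=0$, and the variables $A$, $P$, $x_1$, $x'$ below are absent. We may assume $p<2$, so that $q=p'$.

\subsection*{Reduction to a kernel}
Let $\chi_1\in C_c^\infty$ be supported very close to $1$, with $\chi_1(1)=1$, and let $F_R(E)=\chi_1(E)e^{iRE^{\theta/2}}$. Dilating $m_{\theta,\beta}$ and multiplying by a fixed test function gives
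\begin{equation}\label{hyp}
\|F_R(\cL)\|_{p\to p}\lesssim R^{\beta/2}.
\end{equation}
As $\theta\ne2$, the equation $\tau=\frac\theta2E^{\theta/2-1}$ defines a function $E(\tau)$ near $\tau_0=\theta/2$. Put $\omega(\tau)=E(\tau)^{\theta/2}-\tau E(\tau)$. Then
\begin{equation}\label{omega}
\omega'(\tau_0)=-1,\qquad\tau_0\,\omega''(\tau_0)=2/(2-\theta).
\end{equation}
By stationary phase and Fourier inversion, $F_R$ differs by a negligible Schwartz function from
$$
F(E)=R^{1/2}\int e^{iR(\tau E+\omega(\tau))}\alpha_R(\tau)\,d\tau .
$$
Here $\alpha_R$ is bounded in $C^\infty$ and supported close to $\tau_0$, and $|\alpha_R|\gtrsim1$ on a fixed neighbourhood of $\tau_0$.

Let $\mathcal K$ be the kernel of $F(\cL)$. The kernel of $F_R(\cL)$ is the image under $F_R(\cL)$ of a fixed Schwartz function $f$. For any $\psi\in C_c^\infty(\so(n))$ we have $\|\psi(RU)f\|_p\lesssim R^{-d_2/q}$. So \eqref{hyp} implies
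\begin{equation}\label{Kp}
\|\mathcal K\|_p\lesssim R^{\beta/2},\qquad\|\psi(RU)\mathcal K\|_p\lesssim R^{\beta/2-d_2/q}.
\end{equation}

\subsection*{The lowest Landau level}
If $k\ge1$, choose $A_0$ with $\ker e''(A_0)=\R A_0$. Scale it so that $e_0=e(A_0)$ satisfies
\begin{equation}\label{e0}
e_0<1,\qquad1-e_0\ne1/(2-\theta).
\end{equation}
If $k=0$, then \eqref{e0} holds with $e_0=0$, because $\theta\ne1$. We use the coordinates
$$
\mu=g_P^T\diag(A,W/R)g_P,\qquad d\mu=R^{-c}|\det A|^\nu\,dA\,dW\,dP,
$$
with $A$ near $A_0$, $P\in\R^{2k\times\nu}$ near $0$ and $W\in\so(\nu)$ small. We split $x=(x_1,x_2)$ and $u=(u_{ij})$ into the corresponding blocks.

The map $J_\mu$ has $2kr$ eigenvalues of size $\approx1$ and $\nu r$ eigenvalues of size $O(|W|/R)$. Let $\Pi'_\mu,\Pi''_\mu$ be the two spectral projections, let $J'_\mu,J''_\mu$ be the two parts of $J_\mu$, and put $x'=\Pi'_\mu x$, $x''=\Pi''_\mu x$. All of these are smooth in $\mu$. When $W=0$ we have $J_\mu''=0$, and $\Pi''_\mu$ is the orthogonal projection onto $\{x_1+Px_2=0\}$, which does not depend on $A$.

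By Mehler's formula (see \cite{MM16}), the kernel of $e^{-\zeta\cL}$ has partial Fourier transform
$$
(4\pi\zeta)^{-nr/2}\det\Bigl(\frac{\zeta|J_\mu|}{\sinh\zeta|J_\mu|}\Bigr)^{1/2}\exp\Bigl(-\tfrac14\bigl\langle|J_\mu|\coth(\zeta|J_\mu|)x,x\bigr\rangle\Bigr).
$$
This is a function of $x'$ times a function of $x''$. The first factor has an orthogonal Laguerre expansion whose lowest term is $e^{-\zeta\tr|J'_\mu|/2}\,\mathcal G_\mu(x')$, where
$$
\mathcal G_\mu(x')=\det(|J'_\mu|/2\pi)^{1/2}\exp\bigl(-\tfrac14\langle|J'_\mu|x',x'\rangle\bigr).
$$
The second factor extends to $\zeta=-iR\tau$, since $W$ is small. Hence the orthogonal projection of $\mathcal K^\mu$ onto $\mathcal G_\mu\otimes L^2(dx'')$ is $\mathcal G_\mu(x')\mathcal H_\mu(x'')$, where for $x=Rz$
\begin{equation}\label{H}
\mathcal H_\mu(x'')=R^{(1-\nu r)/2}\int e^{iR\Psi}\,\tilde\alpha\,\alpha_R(\tau)\,d\tau,
\end{equation}
$$
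\Psi=\omega(\tau)+\tfrac\tau2\tr|J'_\mu|-\tfrac14\bigl\langle R|J''_\mu|\cot(\tau R|J''_\mu|)\Pi''_\mu z,\Pi''_\mu z\bigr\rangle .
$$
The phase $\Psi$ and the nonvanishing factor $\tilde\alpha$ are smooth functions of $(A,W,\tau,P,z,1/R)$ up to $1/R=0$. At $P=0$, $1/R=0$ and $z_1=0$, the phase becomes
$$
\Psi_0=\omega(\tau)+\tau e(A)+\tau^{-1}\Theta(\tau W,z),\qquad\Theta(W,z)=-\tfrac14\bigl\langle|J^0_W|\cot|J^0_W|\,z,z\bigr\rangle .
$$
Here $J^0_W$ is the compression of $J_{\diag(0,W)}$ to $\{z_1=0\}$. It is the structure map of the group $G_{\nu,r}$ with the induced inner product.

\begin{lemma}\label{base}
There are $z_0\in\R^{\nu\times r}$ and arbitrarily small $W_0$ such that, at $(A_0,W_0,\tau_0,z_0)$:
\begin{enumerate}
\item[(i)] $\partial_\tau\Psi_0=0$ and $\partial_\tau^2\Psi_0\ne0$;
\item[(ii)] the Hessian of $\Psi_0$ in $(A,W,\tau)$ is invertible;
\item[(iii)] with $v_0=-\nabla_W\Psi_0\in\so(\nu)$, the matrix $(z_0\,|\,v_0)$ has rank $\nu$.
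\end{enumerate}
\end{lemma}

\begin{proof}
Martini and M\"uller \cite{MM16} proved that on every two-step stratified group, with any inner product, $\nabla_W^2\Theta(W,z)$ is invertible at some point with $\|J^0_W\|<\pi$. By analyticity such points are dense in that region. Choose one, $(\tau_0W_0,z_0)$, with $W_0$ small. Then $z_0\ne0$, so $(z_0\,|\,v)$ has rank $\nu$ for a dense open set of $v\in\so(\nu)$. As $W\mapsto\nabla_W\Theta$ is a local diffeomorphism, a small change of $W_0$ gives (iii).

These properties survive multiplication of $z_0$ by a positive scalar. We have
$$\partial_\tau\Psi_0=e_0-1+\frac{\langle z_0,z_0\rangle}{4\tau_0^2}\,(1+O(|W_0|)),$$
so we can scale $z_0$ to make this vanish. Then \eqref{omega} gives
$$
\tfrac12\tau_0\,\partial_\tau^2\Psi_0=\frac1{2-\theta}-(1-e_0)+O(|W_0|),
$$
and (i) follows from \eqref{e0}.

For (ii), first let $k\ge1$ and let $(\dot A,\dot W,\dot\tau)$ be a null vector of the Hessian. The $A$ equation is $\tau_0e''(A_0)\dot A+\dot\tau\nabla e(A_0)=0$. Pairing it with $A_0$ gives $\dot\tau e_0=0$. So $\dot\tau=0$ and $\dot A=tA_0$ for some $t$. The $W$ equation now gives $\dot W=0$, and the $\tau$ equation gives $te_0=0$.

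If $k=0$, our point is a critical point of
$$\Psi_0+v_0\cdot W=\omega(\tau)+\tau^{-1}(\Theta(w,z_0)+v_0\cdot w),\qquad w=\tau W .$$
In the variables $(w,\tau)$ the Hessian is block diagonal, with blocks $\tau_0^{-1}\nabla_w^2\Theta$ and $\omega''+2\omega'/\tau_0$. The latter is nonzero by \eqref{omega}, since $\theta\neq1$.
\end{proof}

\subsection*{The test function}
Fix a small neighbourhood of $(A_0,W_0,\tau_0,0,z_0)$ in the variables $(A,W,\tau,P,z)$, on which, for large $R$, the first two derivatives of $\Psi$ in $(A,W,\tau)$ are close to those in Lemma \ref{base}. Choose $\chi_1$ so that $\alpha_R$ is supported well inside it. Then take bump functions $0\le\eta_1,\eta_2\le1$ of much smaller support, equal to $1$ near $(A_0,W_0,0)$ and near $z_0$ respectively. Define $h$ on $G$ by
$$
h^\mu(x)=\eta_1(A,W,P)\,\eta_2(x''/R)\,\mathcal G_\mu(x')\mathcal H_\mu(x'').
$$
By (i) and stationary phase in \eqref{H}, $|\mathcal H_\mu|\approx R^{-\nu r/2}$ on the support of $\eta_1\eta_2$. Plancherel's theorem and the orthogonality noted above give
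\begin{equation}\label{mass}
\int_G\mathcal K\,\overline h\approx R^{-c},\qquad\|h\|_2^2\lesssim R^{-c}.
\end{equation}

\begin{lemma}\label{sup}
With $D=d+2k(\nu-r)$ we have $\|h\|_\infty\lesssim R^{-c-D/2}$.
\end{lemma}

\begin{proof}
By the decay of $\mathcal G_\mu$, the value $h(x,u)$ is negligible unless $z=x/R$ is close to $z_0$. For such $x$,
\begin{equation}\label{hint}
h(x,u)=R^{(1-\nu r)/2-c}\int e^{iR\Psi+i\mu\cdot u}\,\mathcal A\;dA\,dW\,d\tau\,dP .
\end{equation}
The projection $\Pi'_\mu$ differs from its value at $W=0$ by $R^{-1}$ times a smooth function, and that value does not depend on $A$. So the amplitude satisfies, for all $N$ and all multi-indices,
\begin{equation}\label{amp}
|\partial_{A,W,\tau}^{\,\iota}(R^{-1}\partial_P)^{\iota'}\mathcal A|\lesssim(1+|x_1+Px_2|)^{-N}.
\end{equation}
Moreover
$$
\mu\cdot u=A\cdot(u_{11}+Pu_{21}+u_{12}P^T+Pu_{22}P^T)+R^{-1}W\cdot u_{22}.
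$$
Integration by parts in $W$ shows that \eqref{hint} is negligible unless $v=u_{22}/R^2$ is close to $v_0$. We assume this from now on.

Put $Z=(u_{12}+Pu_{22})/R$. Then $R^{-1}\nabla_P(\mu\cdot u)=A^TZ$ and $R^{-1}\partial_PZ=O(1)$. The operator
$$(1+|A^TZ|^2)^{-1}\bigl(1-iR^{-1}(A^TZ)\cdot\nabla_P\bigr),$$
formed with the Euclidean product on $\R^{2k\times\nu}$, fixes $e^{i\mu\cdot u}$. Also $R^{-1}\partial_P$ only multiplies $e^{iR\Psi}$ by a smooth bounded function. After repeated integration by parts we may therefore assume that \eqref{amp} holds with $(1+|x_1+Px_2|+|Z|)^{-N}$ on the right.

For fixed $P$, the phase $\mu\cdot u$ is linear in $(A,W)$. By (ii) and stationary phase, the integral in $(A,W,\tau)$ is therefore
$$
O\Bigl(R^{-\frac12\left(\binom{2k}2+c+1\right)}(1+|x_1+Px_2|+|Z|)^{-N}\Bigr),
$$
uniformly in $u$. The affine map $P\mapsto(x_1+Px_2,Z)$ has linear part $P\mapsto RP(z_2\,|\,v)$, which has size $\approx R|P|$ by (iii). So integration in $P$ gains $R^{-2k\nu}$. Since $d=nr+\binom{2k}2+2k\nu+c$, the total exponent of $R$ is
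$$
-c-\tfrac12\Bigl(\nu r+\tbinom{2k}2+c+4k\nu\Bigr)=-c-D/2 .\qedhere
$$
\end{proof}

By \eqref{mass} and Lemma \ref{sup},
$$\|h\|_q\le\|h\|_2^{2/q}\|h\|_\infty^{2a}\lesssim R^{-c+c/q-Da}.$$
H\"older's inequality and \eqref{mass} then give
\begin{equation}\label{final}
\|\mathcal K\|_p\gtrsim R^{Da-c/q}.
\end{equation}
For $k\ge1$ the exponent is $\sigma_k(p)$, so $\beta/2\ge\sigma_k(p)$ by \eqref{Kp}. For $k=0$, choose $\psi$ with $\psi(R\mu)=1$ whenever $h^\mu\ne0$. Then \eqref{final} also holds for $\psi(RU)\mathcal K$, with $D=d$ and $c=d_2$. The second estimate in \eqref{Kp} gives $\beta/2\ge da$. This proves Theorem \ref{lower}.

\end{document}
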